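\documentclass[12pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\tS}{\tilde\Sigma}
\newcommand{\tY}{\tilde Y}
\newcommand{\Zo}{Z^\circ}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\hyp}{\mathrm{hyp}}

\begin{document}
\title{Surfaces with smoothly orbit-equivalent magnetic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Magnetic flows, Anosov flows, rigidity, Toda equation, twistor space}
\subjclass{37D40, 37C15, 35L72, 53C28}
\begin{abstract}
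We classify the Anosov magnetic flows of a closed surface up to smooth orbit-equivalence. Modulo isotopy and scaling, every equivalence class is a line. It is parametrized by the magnetic flux, contains exactly one exact system, and runs from one horocycle flow to the other. These lines are the trajectories of a quasilinear wave equation, the $SU(\infty)$ Toda equation, and the main step is a proof that this equation has a global smooth solution for all Anosov initial data.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
On a surface of curvature $-1$, the magnetic flows of constant intensity $\mu\in(-1,1)$ are all smooth time changes of the geodesic flow: their orbits are the curves equidistant from geodesics. At $\mu=\pm1$ this family ends in the horocycle flows. In variable curvature a weak magnetic flow is still orbit-equivalent to the geodesic flow \cite{Grognet}, and Hasselblatt and Wang \cite{HW} determine when this persists for nonpositive magnetic curvature. These equivalences are only homeomorphisms, and it is natural to ask when a smooth one exists.

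The known rigidity theorems suggest that constant curvature is exceptional here. We show that it is not. If the metric is allowed to move together with the field, then every Anosov magnetic flow lies in a family just like the one above, and there are no other smooth orbit-equivalences.

\subsection{Main results}
Throughout, $\Sigma$ is a closed connected oriented surface, and ``smooth'' means $C^\infty$. A \emph{magnetic system} $(g,b)$ consists of a smooth metric and a smooth function on $\Sigma$. Its flow moves at unit speed along the curves of geodesic curvature $b$. We regard it as a flow on the circle bundle $Y$ of oriented directions, which every metric identifies with $T^1\Sigma$. The \emph{homothety} $(g,b)\mapsto(a^2g,b/a)$, $a>0$, does not change the orbits.

\begin{definition}
Two magnetic systems are \emph{smoothly orbit-equivalent} if a smooth diffeomorphism of $Y$ isotopic to the identity takes the oriented orbits of one to those of the other. If $\chi(\Sigma)<0$, the \emph{normalized flux} of $(g,b)$ is
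\[
\mu(g,b)=\frac{\Phi}{\sqrt{c_\Sigma A}},\qquad\text{where}\quad \Phi=\int_\Sigma b\,dA,\quad A=\int_\Sigma dA,\quad c_\Sigma=-2\pi\chi(\Sigma).
\]
\end{definition}
The normalized flux is invariant under homothety. It equals $b$ when $b$ is constant and the curvature is $-1$, and it vanishes precisely when the magnetic form $b\,dA$ is exact.

\begin{theorem}[Classification]\label{thm:main}
The normalized flux of an Anosov magnetic system lies in $(-1,1)$. For every Anosov magnetic system and every $\mu\in(-1,1)$ there is a smoothly orbit-equivalent system with normalized flux $\mu$. It is unique up to homothety and pullback by diffeomorphisms isotopic to the identity.
\end{theorem}

Thus every Anosov magnetic flow is a smooth time change of an essentially unique exact one, and the geodesic flow of every negatively curved metric is a smooth time change of nonexact magnetic flows. The systems in Theorem~\ref{thm:main} are found by solving
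\begin{equation}\label{eq:toda}
\partial_tg=2b\,g,\qquad \partial_t(b\,dA)=-K\,dA,
\end{equation}
where $K$ is the Gaussian curvature of $g$. For $g=e^{2u}|dz|^2$ this says that $b=u_t$ and $(e^{2u})_{tt}=2\Delta u$, which is the $SU(\infty)$ Toda equation. We prove the following about it.

\begin{description}
\item[Deformation (Proposition~\ref{prop:lax})] Along any smooth solution of \eqref{eq:toda}, all the systems $(g_t,b_t)$ are smoothly orbit-equivalent. No hyperbolicity is needed for this.
\item[Global existence (Theorem~\ref{thm:global})] If $(g_0,b_0)$ is Anosov, then the solution exists and is smooth for all $t\in\R$. There is no smallness assumption.
\item[Horocyclic limits (Theorem~\ref{thm:limit})] In that case the rescaled systems converge, in an $L^1$ sense, to the two horocycle flows of the hyperbolic metric conformal to $g_0$ as $t\to\pm\infty$.
\item[Conjugacy (Corollary~\ref{cor:conj})] Unless $K$ and $b$ are both constant, the systems smoothly \emph{conjugate} to a given Anosov system form a discrete set. No assumption on area or flux is needed.
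\end{description}
For general data, solutions of \eqref{eq:toda} can collapse or form shocks in finite time. We do not know whether global existence extends to the nonuniformly hyperbolic flows of \cite{HW}. It fails for the horocycle flow.

\subsection{Organization of this article}
Section~\ref{sec:back} collects what we need about Anosov magnetic flows. Section~\ref{sec:toda} constructs the orbit-equivalences and extends them to biholomorphisms of a complex surface bounded by $Y$. This turns each point of spacetime into a holomorphic disc in one fixed complex surface, and the conformal factor into the derivative of that disc at its center.

Section~\ref{sec:global} is the heart of the paper. The Anosov property makes the complex surface pseudoconvex, and the resulting Schwarz lemma prevents collapse. It also yields many holomorphic first integrals. These give compactness of the discs up to the boundary, which prevents shocks. Section~\ref{sec:class} deduces the classification, and Section~\ref{sec:ex} gives examples.

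\subsection{Some prior works on rigidity and on the Toda equation}
Burns and Matveev \cite{BM} prove rigidity of magnetic systems that have the same trajectories on the underlying manifold. Grognet \cite{Grognet} studies magnetic flows with the marked length spectrum of a geodesic flow, and Paternain \cite{Pat} characterizes those conjugate to a horocycle flow.

Guillarmou, Lefeuvre and Paternain \cite{GLP} prove marked length spectrum rigidity for Anosov metrics on surfaces. Building on this, Echevarr\'ia Cuesta \cite{Ech} shows that a smooth orbit-equivalence of Anosov magnetic flows determines the conformal class. This is the result closest to Theorem~\ref{thm:main}, and our uniqueness statement depends on it. Assenza, De Simoi, Marshall Reber and Terek \cite{ADMT} recover the metric from a volume-preserving conjugacy when the fluxes agree. Beaufort, Mu\~noz-Thon and Richardson \cite{BMR} treat the marked action spectrum of exact systems, locally and within a conformal class. Our argument within a conformal class is a version of Katok's \cite{Katok}. The existence statement of Theorem~\ref{thm:main} goes in the direction opposite to all of these results.

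The Toda equation arose in the study of self-dual and Einstein--Weyl metrics \cite{BF,Ward}, and it is well known to have a Lax pair of vector fields. Manakov and Santini \cite{MS} use one to study wave breaking on the plane. Proposition~\ref{prop:lax} amounts to reading such a pair as a magnetic flow together with a symmetry. In a related spirit, Agapov, Bialy and Mironov \cite{ABM} use a quasilinear evolution to deform integrable geodesic flows of the torus into integrable magnetic flows.

The use of holomorphic discs with boundary on a space of geodesics is due to LeBrun and Mason \cite{LM1,LM2}. Our complex surface is the magnetic version of the transport twistor space of \cite{BP,BLP}, and the map $\beta$ below is akin to the blow-down maps of \cite{BMP}. We construct invariant distributions as in \cite{PSU,Ainsworth} and smooth first integrals by the method of Pestov and Uhlmann \cite{PU}.

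\section{Background}\label{sec:back}
\subsection{Magnetic flows}
Let $z$ be a conformal coordinate, $g=e^{2u}|dz|^2$. Let $\theta$ be the angle in the fibers of $Y$, and put $\zeta=e^{i\theta}$ and $V=\partial_\theta$. The geodesic and horizontal vector fields are
\begin{equation}\label{eq:frame}
X=\eta_++\eta_-,\quad H=i(\eta_+-\eta_-),\qquad\text{where}\quad \eta_+=e^{-u}\zeta(\partial_z+iu_zV),\quad\eta_-=\overline{\eta_+}.
\end{equation}
They satisfy $[V,X]=H$, $[V,H]=-X$ and $[X,H]=KV$. The magnetic flow is generated by $F=X+bV$, and
\begin{equation}\label{eq:brackets}
[V,F]=H,\qquad[V,H]=-F+bV,\qquad[F,H]=-bF+K_bV,
\end{equation}
where $K_b=K-Hb+b^2$ is the \emph{magnetic curvature}. So a vector $xF+yH+\dot yV$ is carried along by the flow when
\begin{equation}\label{eq:jacobi}
\dot x=by,\qquad \ddot y+K_by=0.
\end{equation}

The fields $X,H,V,F$ preserve the volume form with $\vol(X,V,H)=1$. Let $\alpha$ be the Liouville form, and use the same notation for a form on $\Sigma$ and its pullback to $Y$. Then
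\[
\omega=\iota_F\vol=d\alpha-b\,dA,\qquad \omega(V,H)=1.
\]
If $\chi(\Sigma)\ne0$, then $\omega$ is exact, because $K\,dA$ is exact on $Y$.

A function on $Y$ decomposes into \emph{modes}, $w=\sum w_k$ with $Vw_k=ikw_k$. The operators $\eta_\pm$ shift the mode by $\pm1$. Consequently
\begin{equation}\label{eq:truncate}
Fw=0\ \text{ and }\ w_0=w_{-1}=0\quad\Longrightarrow\quad F\sum_{k\ge1}w_k=0.
\end{equation}

\subsection{Anosov magnetic flows}
Suppose now that the flow is Anosov. We use the following standard facts. The genus of $\Sigma$ is at least $2$, and the weak stable and unstable bundles are transverse to $V$ \cite{Ghys,DP2}. The weak stable foliation is $C^1$ and has smooth leaves \cite{HK}. The flow preserves volume and so is transitive.

The weak unstable and stable bundles are therefore spanned by $F$ and $H+r^\pm V$. Here $r^+$ and $r^-$ are continuous, nowhere equal, and solve the Riccati equation
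\begin{equation}\label{eq:riccati}
Fr+r^2+K_b=0.
\end{equation}

\begin{lemma}\label{lem:m}
There is a smooth function $m>0$ on $Y$ with $F^2m+K_bm<0$.
\end{lemma}
\begin{proof}
For $m=|r^+-r^-|^{-1/2}$, \eqref{eq:riccati} gives $Fm=\frac12(r^++r^-)m$ and $F^2m+K_bm=-\frac14(r^+-r^-)^2m$. Convolve $m$ along the flow with a narrow smooth kernel, and then replace $m$ in this convolution by a sufficiently close smooth uniform approximation. This changes $m$, $Fm$ and $F^2m$ arbitrarily little.
\end{proof}

Let $\tS$ be the universal cover and $\tY$ its bundle of directions. The next estimate comes from the magnetic Pestov identity \cite{DP1}.

\begin{lemma}\label{lem:pestov}
There is $c>0$ such that every $a\in C^\infty(Y)$ and every $a\in C_c^\infty(\tY)$ satisfies
\[
\sum_k(k^2-1)\|(Fa)_k\|^2\ge c\|Va\|^2 .
\]
\end{lemma}
\begin{proof}
Integration by parts and \eqref{eq:brackets} give
\[
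\|VFa\|^2-\|FVa\|^2=\operatorname{Re}\langle Ha,VFa+FVa\rangle=\|Fa\|^2-\int K_b|Va|^2 .
\]
So the sum in the statement equals
\[
\int|FVa|^2-K_b|Va|^2=\int m^2\Big|F\frac{Va}m\Big|^2-\frac{F^2m+K_bm}{m}|Va|^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:cover}
The flow on $\tY$ has the following properties.
\begin{enumerate}
\item The length of an orbit segment is at most a constant times the distance in $\tS$ between its endpoints. Hence the flow is proper, its orbit space is a smooth surface $P$, and $\omega$ descends to an area form on $P$.
\item There is a $C^1$ first integral $\xi\colon\tY\to\R/2\pi\mathbb Z$ that has degree one on the fibers and satisfies $V\xi>0$.
\item For every trajectory $\gamma$ there is a smooth $1$-form $\lambda$ on $\tS$ with $|\lambda|=1$, $d\lambda=b\,dA$ and $\lambda(\dot\gamma)=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Consider the solution of \eqref{eq:jacobi} with $x(0)=y(0)=0$ and $\dot y(0)=1$. With $y^\pm(\tau)=\exp\int_0^\tau r^\pm$, the function $y$ is a multiple of $y^+(1-y^-/y^+)$. The first factor grows uniformly exponentially and the second increases. So $y(\tau)>0$ and $|x(\tau)|\le Cy(\tau)$ for $\tau>0$.

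The magnetic exponential map $\tau v\mapsto\gamma_v(\tau)$ at a point of $\tS$ is therefore a $C^1$ local diffeomorphism, and $|d\tau|\le1+C$ in the pulled-back metric. This metric is thus complete. Hence the map is a covering, so a diffeomorphism, and $\tau$ is a $(1+C)$-Lipschitz function on $\tS$.

(2) and (3). The weak stable leaves are transverse to the compact fibers, so they are graphs of unit vector fields on $\tS$. Let $\xi$ be the projection along the leaves to one fiber. Let $\lambda$ be dual to the vector field whose graph contains $\dot\gamma$. This graph is tangent to $F$, so $\omega$ vanishes on it, which means that $d\lambda=b\,dA$.
\end{proof}

We write $\pi\colon\tY\to P$ for the quotient map. For $B\subset\tS$, let $P_B$ be the set of orbits that pass over $B$.

\section{The Toda deformation}\label{sec:toda}
In this section the initial system is arbitrary.

\subsection{Orbit-equivalence}
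\begin{proposition}\label{prop:local}
For every $(g_0,b_0)$, equation \eqref{eq:toda} has a unique smooth solution $g_t=e^{2v}g_0$, $b_t=\partial_tv$ on a maximal open interval $J\ni0$. If $v$ and its first derivatives are bounded on every bounded subinterval of $J$, then $J=\R$.
\end{proposition}
\begin{proof}
The equation is $v_{tt}=e^{-2v}(\Delta_0v-K_0)-2v_t^2$. Local existence and uniqueness are standard, as is continuation while a sufficiently high Sobolev norm stays bounded \cite[Chapter 16]{Taylor}.

Apply $k$ spatial derivatives to the equation. The principal coefficient depends only on $v$. So every nonprincipal term is a smooth function of $v$ and the point, times a product of derivatives of $(v_t,\nabla v)$ of total order at most $k$. If $v$ is bounded in $C^1$, the Gagliardo--Nirenberg inequalities bound the $L^2$ norm of such a term by $C_k(1+\|(v_t,\nabla v)\|_{H^k})$. The energy inequality and Gronwall's lemma then bound all Sobolev norms.
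\end{proof}

On $J\times Y$ we regard $X$, $H$ and $F$ as vector fields tangent to the slices $\{t\}\times Y$, and we put
\[
D=\partial_t-H.
\]
Let $\Psi_t\colon Y\to Y$ be the map that follows $D$ from time $t$ back to time $0$.

\begin{proposition}\label{prop:lax}
The map $\Psi_t$ is a smooth orbit-equivalence from $(g_t,b_t)$ to $(g_0,b_0)$, and $\Psi_t^*\omega_0=\omega_t$. Modulo the flow direction, it sends $V$ to a positive multiple of $V$.
\end{proposition}
\begin{proof}
Since $\partial_tu=b$, differentiating \eqref{eq:frame} gives $\partial_tX=-bX+(Hb)V$. Hence
\[
[D,F]=\partial_tF+[F,H]=-2bF+(\partial_tb+2b^2+K)V.
\]
The last coefficient vanishes by \eqref{eq:toda}. Thus
\begin{equation}\label{eq:lax}
[D,F]=-2bF,\qquad [D,V]=bV-F.
\end{equation}
This gives the claims about orbits and about $V$. The derivative of $\vol$ along $D$ is $2b\,\vol$, so that of $\omega=\iota_F\vol$ is zero.
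\end{proof}

\subsection{The twistor space}
Fill in each fiber of $Y$ by the disc $|\zeta|\le1$. This gives a disc bundle $Z$ with $\partial Z=Y$, which depends only on the conformal class. We write $\Zo$ for its interior and identify $\Sigma$ with the zero section.

Replacing $V$ by $i\zeta\partial_\zeta$ in $\zeta F$ and in $D-iF$ gives the vector fields
\begin{align*}
\Xi&=e^{-u}\big(\zeta^2\partial_z+\partial_{\bar z}+(u_{\bar z}-\zeta^2u_z)\zeta\partial_\zeta\big)+ib\zeta^2\partial_\zeta,\\
E&=\partial_t-2ie^{-u}(\zeta\partial_z-\zeta^2u_z\partial_\zeta)+b\zeta\partial_\zeta ,
\end{align*}
whose coefficients are holomorphic in $\zeta$. For fixed $t$, the span $\mathcal D_t$ of $\Xi$ and $\partial_{\bar\zeta}$ is involutive, and $\mathcal D_t\cap\overline{\mathcal D_t}=0$ where $|\zeta|<1$. By the Newlander--Nirenberg theorem, $\mathcal D_t$ is the $(0,1)$-bundle of a complex structure on $\Zo$. The fibers and the zero section are complex curves, and $dz-\zeta^2d\bar z$ is a $(1,0)$-form.

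If we identify $Z\smallsetminus\Sigma$ with $Y\times[0,\infty)$ by $|\zeta|=e^{-s}$, then $\mathcal D_t$ is spanned by
\begin{equation}\label{eq:LM}
L=\cosh s\,X+i\sinh s\,H+bV,\qquad M=V+i\partial_s .
\end{equation}
In particular it does not depend on the coordinate $z$. A first integral of $F$ with only positive modes extends to the holomorphic function $\sum e^{-ks}w_k$, which vanishes on the zero section.

\begin{proposition}\label{prop:twistor}
The map $\Psi_t$ extends to a diffeomorphism of $Z$ that fixes $\Sigma$ pointwise and is biholomorphic from $(\Zo,\mathcal D_t)$ to $(\Zo,\mathcal D_0)$. The extension is obtained by following curves whose projections to $\Sigma$ have $g_{t'}$-speed at most $1$ at each time $t'$. With $\nu=e^{-u(0,z)}\zeta$, the holomorphic discs $f_{t,z}(\zeta)=\Psi_t(z,\zeta)$ satisfy
\begin{equation}\label{eq:center}
\nu(f_{t,z}(\zeta))=e^{-u(t,z)}\zeta+O(|\zeta|^2).
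\end{equation}
\end{proposition}
\begin{proof}
By \eqref{eq:lax}, $[E,\Xi]=(\zeta^{-1}E\zeta-2b)\,\Xi$ for $|\zeta|=1$, hence for all $\zeta$ by analytic continuation. So $E$, $\Xi$ and $\partial_{\bar\zeta}$ span an involutive bundle on $J\times Z$. It contains the vector field
\[
R=E+\frac{2i\bar\zeta}{1+|\zeta|^2}\,\Xi+c\,\partial_{\bar\zeta},
\]
where $c$ is the conjugate of the coefficient of $\partial_\zeta$. The coefficient of $\partial_z$ is $-2ie^{-u}\zeta/(1+|\zeta|^2)$ and that of $\partial_{\bar z}$ is its conjugate. So $R$ is real, and its projection to $\Sigma$ has speed at most $1$. In the interior, $R$ is the only real section with $dt(R)=1$, so it is globally defined.

We have $R=D$ on the boundary and $R=\partial_t$ on the zero section. The flow of $R$ preserves the involutive bundle and the slices, hence the bundles $\mathcal D_t$. Finally $R\zeta=b\zeta+O(|\zeta|^2)$, so $R(e^{-u}\zeta)=O(|\zeta|^2)$. This gives \eqref{eq:center}.
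\end{proof}

\section{Global existence for Anosov data}\label{sec:global}
\begin{theorem}\label{thm:global}
If $(g_0,b_0)$ is Anosov, then the solution of \eqref{eq:toda} is smooth on $\R\times\Sigma$.
\end{theorem}

By Proposition~\ref{prop:local} and \eqref{eq:center}, we have to control the discs $f_{t,z}$ and their first variations. In this section, $F$, $P$ and the complex structure of $\Zo$ are those of time $0$.

\subsection{Absence of collapse}
\begin{lemma}\label{lem:psh}
Let $m$ be as in Lemma~\ref{lem:m} and put $\varrho=sm$. Then $\rho=\varrho^2-\varrho$ is strictly plurisubharmonic for small $s>0$.
\end{lemma}
\begin{proof}
For $(0,1)$-fields $Q$ and $Q'$, the Levi form of $\varrho$ is $\mathcal L(Q',Q)=\bar Q'Q\varrho-[\bar Q',Q]^{0,1}\varrho$. From \eqref{eq:LM},
\[
V^{0,1}=\frac M2,\qquad H^{0,1}=\frac{L}{2i\sinh s},\qquad X^{0,1}=\frac{L-bM}{2\cosh s}.
\]
Moreover $[\bar M,M]=0$ and
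\[
[\bar M,L]=2\cosh s\,H-2i\sinh s\,X,\qquad[\bar L,L]=2i\sinh s\,\big((K\cosh s-Hb)V-bX\big).
\]
Since $M\varrho=im+O(s)$ and $L\varrho=sFm+O(s^2)$, we obtain
\[
\mathcal L(M,M)=O(s),\qquad \mathcal L(M,L)=O(s),\qquad\mathcal L(L,L)=s(F^2m+K_bm)+O(s^2).
\]
In the middle entry, two terms $-iFm$ have canceled. The Levi form of $\rho$ on $Q=a_1L+a_2M$ is therefore
\[
-(1-2\varrho)\mathcal L(Q,Q)+2|Q\varrho|^2\ge cs|a_1|^2-Cs|a_1||a_2|+c|a_2|^2
\]
with $c>0$. This is positive definite for small $s$.
\end{proof}

\begin{lemma}\label{lem:green}
There is a plurisubharmonic function $\Lambda\le0$ on $\Zo$ such that $\Lambda-\log|\zeta|$ is bounded near $\Sigma$.
\end{lemma}
\begin{proof}
A holomorphic $1$-form on $\Sigma$ defines a function $w_1$ of mode $1$ with $\eta_-w_1=0$. So $Fw_1$ has only the modes $1$ and $2$. Let $T$ be the projection to the modes $|k|\ge2$. By Lemma~\ref{lem:pestov},
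\[
|\langle w_1,Fa\rangle|\le C\|Va\|\le C'\|VTFa\|\qquad\text{for all }a\in C^\infty(Y).
\]
Hence there is $q\in L^2(Y)$ with $\langle w_1,Fa\rangle=\langle q,VTFa\rangle$ for all $a$, that is, $F(w_1+TVq)=0$. By \eqref{eq:truncate}, the positive modes of this distribution also form a first integral. Their norms grow at most linearly, so they sum to a locally square-integrable solution of the Cauchy--Riemann equations on $\Zo$. This is a holomorphic function that vanishes on $\Sigma$ and has normal derivative $w_1$.

The holomorphic $1$-forms of $\Sigma$ have no common zero. So there are finitely many holomorphic functions $w^j$ on $\Zo$ such that $\sum|w^j|^2$ is comparable to $|\zeta|^2$ near $\Sigma$.

By Lemma~\ref{lem:psh}, $-\log(-\rho)$ extends to an exhaustion of $\Zo$ that is strictly plurisubharmonic outside a compact set. By Grauert's theorem \cite{Grauert}, a manifold with such an exhaustion is holomorphically convex. Holomorphic functions are constant on $\Sigma$, so the common zero set of those that vanish on $\Sigma$ lies in the holomorphic hull of $\Sigma$ and is compact. For small $\epsilon>0$ we can therefore add finitely many such functions to the $w^j$ so that there is no common zero on $\{\rho=-2\epsilon\}$.

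Put $\Lambda_0=\frac12\log\sum|w^j|^2$. Choose an increasing affine function $\Lambda_1$ of $\rho$ with $\Lambda_1<\Lambda_0$ on $\{\rho=-2\epsilon\}$ and $\Lambda_1>\Lambda_0$ on $\{\rho=-\epsilon\}$. Take $\Lambda_0$ inside the first level set, $\max(\Lambda_0,\Lambda_1)$ between the two, and $\Lambda_1$ outside the second. The result is plurisubharmonic and bounded above, and we subtract a constant.
\end{proof}

\begin{proposition}\label{prop:nocollapse}
There is $c>0$ with $g_t\ge c\,g_0$ for all $t\in J$.
\end{proposition}
\begin{proof}
The function $\Lambda(f_{t,z}(\zeta))-\log|\zeta|$ is subharmonic on the punctured disc and bounded near $0$. By the maximum principle it is nonpositive. Letting $\zeta\to0$ in \eqref{eq:center} gives $u(0,z)-u(t,z)\le C$.
\end{proof}

\subsection{Holomorphic first integrals}
We now work over $\tS$, with a global conformal coordinate $z$, and keep the notation $Z$ and $f_{t,z}$ for the lifted objects.

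\begin{lemma}\label{lem:PU}
Let $U\subset\tS$ be open and relatively compact. For smooth functions $a_0$ and $a_{-1}$ of modes $0$ and $-1$, defined over a fixed neighborhood of $\bar U$, there is $W\in C^\infty(P)$ such that $W\circ\pi$ has the modes $a_0$ and $a_{-1}$ over $U$. It can be chosen to depend linearly and continuously on $(a_0,a_{-1})$ in the $C^\infty$ topology.
\end{lemma}
\begin{proof}
For compactly supported $q=q_0+q_{-1}$, let $Iq\in C_c^\infty(P)$ be the integral of $q$ along orbits. We first show that $I$ is injective. If $Iq=0$, then integrating $q$ over backward half-orbits gives a function $a$ with $Fa=q$. It vanishes at every vector whose forward or backward half-orbit misses the support of $q$. So it has compact support by Lemma~\ref{lem:cover}(1), and Lemma~\ref{lem:pestov} gives $Va=0$. Then $\eta_+a=q_1=0$, so $a$ is antiholomorphic on $\tS$ and hence zero.

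The adjoint $I^*$ sends $W$ to the modes $0$ and $-1$ of $W\circ\pi$. Regard $I^*I$ as acting on pairs of functions on $\tS$. The contribution of orbit times away from $0$ is smoothing, because the magnetic exponential maps are local diffeomorphisms. The contribution of small times is a classical pseudodifferential operator of order $-1$ \cite[\S4 and Appendix B]{DPSU}. At a covector $\kappa$, the $(j,k)$ entry of its principal symbol is a fixed positive multiple of $|\kappa|^{-1}\sum e^{i(k-j)\theta}$, where the sum is over the two directions $\theta$ annihilated by $\kappa$. These directions are opposite, so the symbol is a positive multiple of the identity.

Let $0\le\chi\le1$ be a cutoff equal to $1$ on $U$, and embed a neighborhood of its support in a closed surface. There the operator
\[
N=\chi I^*I\chi+(1-\chi)(1-\Delta)^{-1/2}(1-\chi)
\]
is elliptic, self-adjoint and injective, hence invertible on $C^\infty$. Take $W=I\chi N^{-1}\chi(a_0+a_{-1})$.
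\end{proof}

Let $B\subset\tS$ be compact. A \emph{holomorphic first integral over $B$} is a smooth function $w$ near $P_B$ such that $w\circ\pi$ has only positive modes over a neighborhood of $B$. We also write $w$ for its extension to the part of $Z$ over that neighborhood. The extension is smooth up to the boundary, holomorphic in the interior, and zero on the zero section.

\begin{proposition}\label{prop:integrals}
For every compact $B\subset\tS$ the following hold.
\begin{enumerate}
\item There is a smooth map $\Theta$ from a neighborhood of $P_B$ to $\R/2\pi\mathbb Z$ such that $\Theta\circ\pi$ has degree one and positive derivative on each fiber over $B$.
\item There are holomorphic first integrals $\beta=(w^0,\dots,w^d)$ over $B$ that embed a neighborhood of $P_B$ as a totally real surface in $\C^{d+1}$. The extension of $\beta$ is an immersion at all points of $\Zo$ over $B$ that are close enough to $\partial Z$.
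\item Every $p\in P_B$ has a \emph{peak function}: a holomorphic first integral $\psi$ over $B$ with $\psi(p)=1$ and $|\psi|<1$ on $P_B\smallsetminus\{p\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:cover}(1) there are relatively compact open sets $U'\supset B$ and $U$ such that $U$ contains every trajectory segment with both ends in $U'$. A smooth $C^1$-approximation $\Theta$ of $\xi$ on $P$ satisfies (1), even over a neighborhood of $\bar U$.

Let $W\in C^\infty(P)$, and consider $We^{in\Theta}$ for large $n$. For $k\le0$ we have $V(n\Theta-k\theta)\ge cn+|k|$. Integration by parts in $\theta$ shows that the sum of the nonpositive modes is $O(n^{-\infty})$ in $C^\infty$ over a neighborhood of $\bar U$. By Lemma~\ref{lem:PU}, we can remove the modes $0$ and $-1$ over $U$ by subtracting a first integral of size $O(n^{-\infty})$. By \eqref{eq:truncate}, we can then discard the remaining negative modes. The result is $F$-invariant over $U$, so it descends to $P_{U'}$. We have constructed holomorphic first integrals
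\[
w_n[W]=We^{in\Theta}+O(n^{-\infty})
\]
over $B$ that depend linearly on $W$.

For (2), let $(W^1,\dots,W^d)$ embed $P$ in $\R^d$, and put $w^0=w_n[1]$ and $w^j=w_n[W^j]$. As $n\to\infty$, the quotients $w^j/w^0$ converge to $W^j$ in $C^1$ near $P_B$. So for large $n$, $\beta$ is an embedding, and the vectors $V\beta$ and $H\beta$ are linearly independent over $\C$. The image is thus totally real. The independence persists near $\partial Z$, so $d\beta$ has complex rank $2$ there.

For (3), take $W>0$ with a unique and nondegenerate maximum at $p$. Take real functions $W'$ and $W''$ whose differentials at $p$ are independent. For small $a\in\R^2$, the modulus of $w_n[W+a_1W'+a_2W'']$ converges smoothly to $W+a_1W'+a_2W''$. By the inverse function theorem there are parameters $a(n)\to0$ for which this modulus has a critical point at $p$. For large $n$ it is the unique maximum on $P_B$. Divide by the value at $p$.
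\end{proof}

\subsection{Compactness of the discs}
Fix a bounded interval $J'\subset J$ containing $0$, and a compact set $B_0\subset\tS$ that projects onto $\Sigma$. By Propositions~\ref{prop:twistor} and~\ref{prop:nocollapse}, all the discs $f_{t,z}$ with $(t,z)\in J'\times B_0$ lie over one compact set $B$. Apply Proposition~\ref{prop:integrals} to this set.

For such a disc $f$, the map $G=\beta\circ f$ is holomorphic on $\D$ and smooth on $\bar\D$. Its boundary values are $\beta\circ\ell$, where $\ell(\theta)=\pi(f(e^{i\theta}))$ is a loop in $P_B$. By Proposition~\ref{prop:lax}, $\ell'$ is a positive multiple of $d\pi(V)$ at a point over $B$. Hence
\begin{equation}\label{eq:monotone}
\Theta\circ\ell\text{ is increasing of degree one},\qquad|\ell'|\le C(\Theta\circ\ell)',
\end{equation}
where $C$ does not depend on the disc. For any peak function $\psi$, the Schwarz lemma gives
\begin{equation}\label{eq:schwarz}
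|\psi(f(\zeta))|\le|\zeta|,\qquad\text{and likewise}\quad|\psi(z,\zeta)|\le|\zeta|\quad\text{for }z\in B.
\end{equation}

\begin{proposition}\label{prop:compact}
Let $(t_n,z_n)\in J'\times B_0$ and $f_n=f_{t_n,z_n}$. After passing to a subsequence,
\begin{enumerate}
\item $G_n=\beta\circ f_n$ converges in $C^\infty(\bar\D)$ to a map $G$ that embeds $\partial\D$;
\item $f_n$ converges locally uniformly on $\D$ to a proper holomorphic immersion $f\colon\D\to\Zo$;
\item $u(t_n,z_n)$ converges to a finite limit.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) By \eqref{eq:monotone} and Helly's theorem, we may assume that the loops $\ell_n$ converge pointwise to a map $\ell$, and that lifts of $\Theta\circ\ell_n$ converge pointwise to a monotone function $\Theta_\infty$. The function $\beta\circ\ell$ has bounded variation and no negative Fourier coefficients. By the F.~and M.~Riesz theorem, its one-sided limits agree everywhere. The same then holds for $\ell$, so a jump of $\Theta_\infty$ must have size $2\pi$.

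If there were such a jump, then \eqref{eq:monotone} would force $\ell$ to equal a constant $p$ almost everywhere. This is impossible, because the peak function of $p$ has mean zero on every $\ell_n$. So $\Theta_\infty$ is continuous, and the monotone functions converge uniformly. By \eqref{eq:monotone} and the maximum principle, $\ell_n$ and $G_n$ converge uniformly too.

Holomorphic maps with locally bounded derivatives and boundary values in a compact part of a totally real submanifold have subsequences that converge locally smoothly up to the boundary \cite[Theorem 4.1.1]{McS}. If $\max|G_n'|$ were unbounded, then rescaling at the maxima would give a nonconstant limit on a plane or a half-plane. This contradicts equicontinuity. So $G_n\to G$ and $\ell_n\to\ell$ smoothly.

Let $\psi$ be the peak function of $\ell(\theta)$. The limit of $\psi\circ f_n$ has boundary values $\psi\circ\ell$, is bounded by $|\zeta|$, and equals $1$ at $e^{i\theta}$. So its derivative there has modulus at least $1$, and $\ell'(\theta)\ne0$. By \eqref{eq:monotone}, $\Theta\circ\ell$ is a diffeomorphism of the circle. Hence $\ell$ is an embedding.

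(2) Let $r<1$. If points $f_n(\zeta_n)$ with $|\zeta_n|\le r$ accumulated at $y\in\partial Z$, then the peak function of $\pi(y)$ would violate \eqref{eq:schwarz}. So $f_n$ maps $\{|\zeta|\le r\}$ into a fixed compact subset of $\Zo$.

If the derivatives of $f_n$ were not locally bounded, Brody's rescaling would give a nonconstant holomorphic map from $\C$ into a compact subset of $\Zo$. Since $dz-\zeta^2d\bar z$ is a $(1,0)$-form, its $z$-component would be a bounded quasiregular map of $\C$, hence constant. Its $\zeta$-component would then be bounded and holomorphic, hence constant too. So we may assume that $f_n\to f$ locally uniformly.

Suppose that $\zeta_j\to e^{i\theta}$, and let $\psi$ be the peak function of $\ell(\theta)$. Then $\psi(f(\zeta_j))\to1$. The second inequality in \eqref{eq:schwarz} shows that $f(\zeta_j)$ tends to $\partial Z$, so $f$ is proper. If also $f(\zeta_j')=f(\zeta_j)$, then $|\zeta_j'|\to1$ by the first inequality, and $\zeta'_j\to e^{i\theta}$ because $\ell$ is injective. As $G'(e^{i\theta})\ne0$, we get $\zeta_j'=\zeta_j$ for large $j$. Thus the components of $\{(\zeta,\zeta'):f(\zeta)=f(\zeta')\}$ other than the diagonal form a compact analytic subset of $\D^2$, which is a finite set.

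Now suppose that $f'(\zeta_0)=0$. In a holomorphic chart at $f(\zeta_0)$, consider the $\C^2$-valued holomorphic maps
\[
(\zeta,\zeta')\mapsto\frac{f_n(\zeta)-f_n(\zeta')}{\zeta-\zeta'} .
\]
They have no zeros, because $f_n$ is an embedding. Their limit has an isolated zero at $(\zeta_0,\zeta_0)$. Such a zero has positive degree and persists under perturbation, a contradiction.

(3) Each $f_n$ meets the zero section only at $0$, and does so transversely. The proper map $f$ lies over $B$, so it is not contained in the zero section. By Hurwitz's theorem it is transverse to the zero section at $0$. Now apply \eqref{eq:center}.
\end{proof}

\subsection{Absence of shocks}
\begin{proof}[Proof of Theorem~\ref{thm:global}]
By Proposition~\ref{prop:compact}(3), $u$ is bounded on $J'\times B_0$. Let $\delta$ be differentiation with respect to $t$, $\operatorname{Re}z$ or $\operatorname{Im}z$. By Proposition~\ref{prop:local}, it suffices to bound $\delta u(t_n,z_n)$ along a sequence as in Proposition~\ref{prop:compact}.

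Let $\sigma_n$ be the variation $\delta f_{t,z}$ at $(t_n,z_n)$. It is a holomorphic section of $f_n^*T\Zo$, and $\sigma_n(0)$ is bounded because $f_{t,z}(0)=z$. The map $\Gamma_n=d\beta(\sigma_n)$ is holomorphic and smooth on $\bar\D$. Differentiating \eqref{eq:center} gives
\begin{equation}\label{eq:variation}
d\nu(\sigma_n(\zeta))=-(e^{-u}\delta u)(t_n,z_n)\,\zeta+O(|\zeta|^2).
\end{equation}

\emph{The norm $N_n=\|\Gamma_n\|_{L^2(\partial\D)}$ controls $\sigma_n$.} Since $f$ is proper, $d\beta$ is injective along $f$ on an annulus $r_0<|\zeta|<1$. So $|\sigma_n|\le CN_n$ on each compact subannulus. The same bound, with another constant, holds on the disc enclosed by the subannulus. Otherwise, dividing $\sigma_n$ by its maximum on that disc would produce in the limit a nonzero holomorphic section of $f^*T\Zo$ that vanishes on an annulus. By the Cauchy estimates and \eqref{eq:variation}, it is therefore enough to bound $N_n$. Suppose that $N_n\to\infty$.

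\emph{The variation is tangent to the loop, up to a bounded error.} The map $\pi\circ\Psi_t$ pulls the area form of $P$ back to $\omega_t$, and it is constant along $\partial_t-H$. So $\omega(\ell_n',\delta\ell_n)$ equals $1$, $-e^u\sin\theta$ or $e^u\cos\theta$, according to the choice of $\delta$. This is bounded, and $|\ell_n'|$ is bounded below. Hence on $\partial\D$,
\[
\Gamma_n/N_n=a_n\,\partial_\theta G+o(1)\quad\text{in }L^2,
\]
where the functions $a_n$ are real and their $L^2$ norms are bounded above and away from $0$. We may assume that $a_n\to a$ weakly.

Let $\Pi$ be the projection to negative Fourier modes. Then $\Pi(a_n\partial_\theta G)\to0$, so $\Pi(a\,\partial_\theta G)=0$. The commutator of $\Pi$ with the smooth function $\partial_\theta G$ is compact. Hence $\partial_\theta G\cdot\Pi(a_n-a)\to0$ strongly. Since $\partial_\theta G$ has no zeros and $a_n-a$ is real, $a_n\to a$ strongly. In particular $a\ne0$.

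\emph{The limit is a rotation.} Along a subsequence, $\sigma_n/N_n$ converges locally smoothly to a holomorphic section $\sigma$ of $f^*T\Zo$ with $\sigma(0)=0$. The map $\Gamma=d\beta(\sigma)$ lies in the Hardy space $H^2$ and has boundary values $a\,\partial_\theta G=i\zeta aG'$. So $\Gamma\wedge G'$ vanishes on the circle, hence on $\D$. It follows that $\sigma\wedge f'$ vanishes on the annulus, hence on $\D$.

Because $f$ is an immersion and $\sigma(0)=0$, we can write $\sigma=i\zeta\hat af'$ with $\hat a$ holomorphic on $\D$. Then $\Gamma=i\zeta\hat aG'$. As $G'\ne0$ near the circle, $\hat a$ lies in $H^2$ and has the real boundary values $a$. So $a$ is a nonzero real constant, and $\sigma=a\,\partial_\theta f$.

By \eqref{eq:center}, the coefficient of $\zeta$ in $d\nu(\sigma)$ is therefore nonzero and purely imaginary. By \eqref{eq:variation}, it is a limit of real numbers. This contradiction bounds $N_n$ and proves the theorem.
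\end{proof}

\section{Classification and applications}\label{sec:class}
\subsection{Flux and horocyclic limits}
Let $(g_t,b_t)$ be a solution with Anosov initial data. All these systems are Anosov by Proposition~\ref{prop:lax}. By \eqref{eq:toda} and the Gauss--Bonnet theorem, $\Phi'=c_\Sigma$ and $A'=2\Phi$. So
\[
\mathcal H=c_\Sigma A-\Phi^2
\]
is constant. Write $\langle\,\cdot\,\rangle$ for the average over the fibers of $Y$. Averaging \eqref{eq:riccati} for $r=r^\pm$ gives, in the sense of distributions,
\begin{equation}\label{eq:average}
-K=b^2+\langle r^2\rangle+\operatorname{div}S,\qquad |S|^2\le\langle r^2\rangle,
\end{equation}
where the vector field $S$ is the fiber average of $r$ times the unit vector. Integration over $\Sigma$ yields
\begin{equation}\label{eq:hopf}
\int\langle r^2\rangle\,dA+\int(b-\Phi/A)^2\,dA=\mathcal H/A .
\end{equation}
Since $r^+\ne r^-$, we have $\mathcal H>0$. Therefore
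\begin{equation}\label{eq:mu}
t\mapsto\mu(g_t,b_t)=\frac{\Phi}{\sqrt{\Phi^2+\mathcal H}}\quad\text{is a diffeomorphism from $\R$ onto $(-1,1)$.}
\end{equation}

\begin{theorem}\label{thm:limit}
Let $g_\hyp$ be the metric of curvature $-1$ conformal to $g_0$. As $t\to\pm\infty$, the area form and the magnetic form of $(t^{-2}g_t,|t|b_t)$ converge in $L^1$ to those of the horocycle system $(g_\hyp,\pm1)$.
\end{theorem}
\begin{proof}
We have $A=c_\Sigma t^2+O(|t|)$ and $\Phi=c_\Sigma t+O(1)$. So \eqref{eq:hopf} shows that $\langle r^2\rangle^{1/2}$, $S$ and $b-1/t$ are $O(1/|t|)$ in $L^2(g_t)$. It follows that $b^2dA-t^{-2}dA$ and $t^{-1}b\,dA-t^{-2}dA$ are $O(1/|t|)$ in $L^1$.

Write $t^{-2}g_t=e^{2v}g_\hyp$, so that $-K\,dA=(1+\Delta_\hyp v)\,dA_\hyp$. It remains to show that $e^{2v}\to1$ in $L^1$. Test \eqref{eq:average} with $\tanh v$. Since $|\nabla\tanh v|^2\le\nabla v\cdot\nabla\tanh v$ and the Dirichlet integral is conformally invariant,
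\[
\|\nabla\tanh v\|^2+\int(e^{2v}-1)\tanh v\,dA_\hyp\le\|S\|\,\|\nabla\tanh v\|+O(1/|t|).
\]
Hence $\int(e^{2v}-1)^2/(e^{2v}+1)\,dA_\hyp\to0$. As $\int e^{2v}dA_\hyp$ is bounded, the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsection{Uniqueness}
\begin{theorem}[{\cite{Ech}}]\label{thm:ech}
If two Anosov magnetic systems $(g_1,b_1)$ and $(g_2,b_2)$ are smoothly orbit-equivalent, then the pullback of $g_2$ by some diffeomorphism of $\Sigma$ isotopic to the identity is conformal to $g_1$.
\end{theorem}

\begin{lemma}\label{lem:katok}
Let $(g_1,b_1)$ and $(g_2,b_2)$ be Anosov systems with $g_2=e^{2v}g_1$ and $\Phi_1=\Phi_2$. If a smooth orbit-equivalence $\phi$ satisfies $\phi^*\omega_2=\omega_1$, then the two systems are equal.
\end{lemma}
\begin{proof}
Put $\Omega_j=b_j\,dA_j$, and write $\Omega_2-\Omega_1=d\kappa$ with a $1$-form $\kappa$ on $\Sigma$. The homotopy formula for an isotopy from the identity to $\phi$ gives a $1$-form $\vartheta$ on $Y$ with $d\vartheta=\phi^*\Omega_2-\Omega_2$. The integral of $\vartheta$ along a curve is the integral of $\Omega_2$ over the strip swept out by the curve.

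The form $\phi^*\alpha_2-\vartheta-\alpha_1-\kappa$ is closed and $\omega_1$ is exact, so their product has integral zero. Also $\kappa(F_1)$ has mean zero on each fiber. So the mean of $(\phi^*\alpha_2-\vartheta)(F_1)$ with respect to $\vol_1$ is $1$.

Let $c$ be an orbit segment of $F_1$ in $\tY$ of length $T$. Let $\gamma_1$ and $\gamma_2$ be the projections of $c$ and $\phi(c)$ to $\tS$, where $\phi$ is lifted along the isotopy. Take the form $\lambda$ of Lemma~\ref{lem:cover}(3) for the second system and $\gamma_2$. The ends of the strip between $\gamma_1$ and $\gamma_2$ have bounded length. By Stokes' theorem,
\[
\int_c(\phi^*\alpha_2-\vartheta)=\operatorname{length}_2(\gamma_2)-\int_{\gamma_2}\lambda+\int_{\gamma_1}\lambda+O(1)=\int_{\gamma_1}\lambda+O(1).
\]
Now average over the initial vector of $c$ in $Y$. The nonnegative defect $\operatorname{length}_2(\gamma_1)-\int_{\gamma_1}\lambda$ has mean
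\begin{equation}\label{eq:defect}
T\Big(\frac1{A_1}\int e^v\,dA_1-1\Big)+O(1).
\end{equation}
Letting $T\to\infty$ gives $A_1\le\int e^v\,dA_1\le\sqrt{A_1A_2}$. By symmetry $A_1=A_2$, and equality in the Cauchy--Schwarz inequality gives $v=0$. So \eqref{eq:defect} is bounded.

Suppose that $b_1\ne b_2$ at some point. A short trajectory of the first system through that point is not critical for $\operatorname{length}-\int\lambda$. So a variation with fixed ends lowers this quantity by some $\epsilon>0$. The change depends only on $d\lambda=\Omega_2$, and one $\epsilon$ serves for an open set of initial vectors. The varied segment still has nonnegative defect, so the original one has defect at least $\epsilon$. The mean defect then grows linearly in $T$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The bound on the normalized flux and the existence statement follow from Theorem~\ref{thm:global}, Proposition~\ref{prop:lax} and \eqref{eq:mu}.

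For uniqueness, let $(g',b')$ be smoothly orbit-equivalent to $(g_0,b_0)$ by a map $\phi$. By Theorem~\ref{thm:ech} we may assume that $g'$ is conformal to $g_0$. The closed forms $\phi^*\omega'$ and $\omega_0$ have the same kernel, so their ratio is a first integral. It is constant by transitivity, and it is positive because $\phi$ preserves the orientations of $Y$ and of the orbits. A homothety by $a$ multiplies $\omega'$ by $a$, so we may assume that $\phi^*\omega'=\omega_0$.

Choose $t$ such that $(g_t,b_t)$ has the same total flux as $(g',b')$. Lemma~\ref{lem:katok}, applied to $\phi\circ\Psi_t$, gives $(g',b')=(g_t,b_t)$. By \eqref{eq:mu}, this $t$ is determined by the normalized flux.
\end{proof}

\subsection{Conjugacy}
A \emph{smooth conjugacy} is a smooth orbit-equivalence that preserves time.

\begin{corollary}\label{cor:conj}
Let $(g_0,b_0)$ be an Anosov system for which $K_0$ and $b_0$ are not both constant. Then the normalized fluxes of the systems smoothly conjugate to it have no accumulation point in $(-1,1)$, and each of them is attained by only one such system up to isotopy.
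\end{corollary}
\begin{proof}
By Theorem~\ref{thm:main}, such a system is, up to isotopy, homothetic to some $(g_t,b_t)$. Each nontrivial free homotopy class $\gamma$ of $\Sigma$ contains exactly one closed orbit (see \cite{Ghys,ADMT}). Let $l_t(\gamma)$ be its length at time $t$. A conjugacy forces $l_t$ to be proportional to $l_0$, and it determines the homothety. From \eqref{eq:lax} and \eqref{eq:toda},
\[
\partial_tl_t(\gamma)=2\int_\gamma b,\qquad\partial_t^2l_t(\gamma)=2\int_\gamma(Db+2b^2)=-2\int_\gamma(K+Hb).
\]
If such times accumulate at $t_*$, then both derivatives at $t_*$ are proportional to $l_{t_*}$.

A smooth function on $\Sigma$ whose integrals over all closed orbits vanish has the form $Fa$ with $a$ smooth, by the smooth Liv\v sic theorem \cite{LMM}. By Lemma~\ref{lem:pestov}, it is zero. So at time $t_*$, first $b$ and then $K$ is constant. By uniqueness for \eqref{eq:toda}, the solution is one of the homogeneous ones in Section~\ref{sec:ex}, up to a shift of time. This contradicts the hypothesis.
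\end{proof}

\section{Examples}\label{sec:ex}
On a hyperbolic surface, \eqref{eq:toda} has the homogeneous solutions
\[
g_t=(t^2+a)\,g_\hyp,\qquad b_t=\frac t{t^2+a},\qquad K_b=-\frac a{(t^2+a)^2}.
\]
For $a>0$ this is, up to homothety, the family of constant fields with which we began. For $a=0$ it is the horocycle flow, and the metric collapses at $t=0$. So nonpositive magnetic curvature does not suffice for Theorem~\ref{thm:global}.

If $g$ is any metric with Anosov geodesic flow, then the solution through $(g,0)$ begins
\[
g_t=\big(1-t^2K+O(t^4)\big)g,\qquad b_t=-tK+O(t^3).
\]
So the field that preserves the smooth orbit structure is, to first order, proportional to the curvature. By Theorem~\ref{thm:limit}, the geodesic flow of $g$ is a smooth time change of magnetic flows whose area and magnetic forms are arbitrarily $L^1$-close to those of a horocycle flow.

Finally, shocks do form without the Anosov property. On a torus with conformal coordinate $z=x+iy$, every solution $u(t,x)$ of $u_t=e^{-u}u_x$ satisfies $(e^{2u})_{tt}=2u_{xx}$. Such a solution is constant along straight characteristics of slope $-e^{-u}$. For nonconstant periodic data these cross, so $u_x$ and $b$ blow up in finite time while $u$ stays bounded.

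\end{document}
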